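\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=2.54cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\gm}{\nabla_{\mu}}
\newcommand{\gt}{\nabla_{t,\mu}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Schr\"odinger equations with arbitrary potentials]{Square roots, Riesz transforms and boundary value problems for Schr\"odinger equations with arbitrary non-negative potentials}
\author{Claude}
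\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger equations $-\operatorname{div}(A\nabla u)+aVu=0$ in $\R^{1+n}_+$ with complex, $t$-independent coefficients of block structure. Dumont and Morris treated $n\ge3$ and $V\in\mathrm{RH}^q$ with $q\ge\max\{\frac n2,2\}$. We allow every $n\ge1$ and every non-negative $V\in L^1_{\rm loc}$. We prove the Kato square root estimate with constants independent of $V$, also under Dirichlet conditions on an arbitrary open set. We then bound the Riesz transform on $L^p$ for $p_-(H)<p<q_+(H)$, without the earlier restriction $p\le2q$, and solve the Dirichlet, Regularity and Neumann problems for $L^p$-type data with $p>1$. The main tool is a two-sided Fefferman--Phong inequality that holds for all potentials.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the equation
\begin{equation}\label{eq}
\mathscr Hu:=-\partial_t(A_{\perp\perp}\partial_tu)-\operatorname{div}_x(A_{\parallel\parallel}\nabla_xu)+aVu=0
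\end{equation}
in $\R^{1+n}_+$, where $n\ge1$. The coefficients are measurable and depend on $x$ only, and $0\le V\in L^1_{\rm loc}(\R^n)$. Put $\varrho:=A_{\perp\perp}$, $\A:=\operatorname{diag}(A_{\parallel\parallel},a)$ and $\gm f:=(\nabla_xf,V^{1/2}f)$. Let $\V:=\{f\in W^{1,2}(\R^n):V^{1/2}f\in L^2\}$, a space in which $C_c^\infty$ is dense. We assume that, for some $0<\lambda\le1\le\Lambda$,
\begin{equation}\label{ell}
|\varrho|,|\A|\le\Lambda,\qquad\Re\varrho\ge\lambda,\qquad\Re\langle\A\gm f,\gm f\rangle\ge\lambda\|\gm f\|_2^2\quad(f\in\V).
\end{equation}
Then \eqref{eq} reads $\partial_t^2u=Hu$, where $H:=\varrho^{-1}\gm^*\A\gm$ is defined through the form on $\V$. We write $H^\sharp$ for the operator with coefficients $(\bar\varrho,\A^*)$, and $H_0:=-\Delta+V$.

When $V\equiv0$, the $L^2$ theory rests on the solution of the Kato conjecture \cite{AHLMT}, and the $L^p$ theory is the subject of the monograph of Auscher--Egert \cite{AE}. Dumont--Morris \cite{DM} extended the latter to $n\ge3$ and potentials in the reverse H\"older class $\mathrm{RH}^q$, $q\ge\max\{\frac n2,2\}$. They start from the square root estimate that Morris--Turner \cite{MT} proved for this class. Our aim is to remove the reverse H\"older hypothesis altogether, so we must begin with the square root.

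The proof applies more generally. Let $\Omega\subseteq\R^n$ be open and $0\le V\in L^1_{\rm loc}(\Omega)$. Replace $W^{1,2}(\R^n)$ by $W_0^{1,2}(\Omega)$ in the definition of $\V$, assume \eqref{ell}, and define $H$ on $L^2(\Omega)$ as above.

\begin{thm}\label{kato}
For every such $\Omega$ and $V$, the operator $H$ has a bounded $H^\infty$-calculus on $L^2(\Omega)$, the domain of $H^{1/2}$ is $\V$, and
\[
\|H^{1/2}f\|_2\eqsim\|\nabla f\|_2+\|V^{1/2}f\|_2\qquad(f\in\V).
\]
The implicit constants depend only on $n$, $\lambda$ and $\Lambda$.
\end{thm}

For $\varrho=1$ and $\Omega=\R^n$, Bailey \cite{Ba} obtained this estimate when $H_0^{\alpha/2}$ controls $(-\Delta)^{\alpha/2}$ and $V^{\alpha/2}$ for some $\alpha\in(1,2]$. For $\varrho=1$ and $V\equiv0$, it is known when $n=1$ \cite{AT} and when $\partial\Omega$ is Ahlfors--David regular \cite{BEH}. The case $\varrho=1$ with general $\Omega$ and sectorial potentials was asserted in a 2019 preprint of Bailey--Ouhabaz \cite{BO}, by letting $\alpha\to1$. To our knowledge that preprint was withdrawn, and the later papers \cite{BEH,MT,DM} retain hypotheses on $\Omega$ or $V$. We use nothing from it.

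In the remaining theorems $\Omega=\R^n$. Let $p_\pm=p_\pm(H)$ be the endpoints of the interval of $p\in(1,\infty)$ for which $\{(1+t^2H)^{-1}\}_{t>0}$ is uniformly bounded on $L^p$. Our $p_-$ is thus the number $p_-(H)\vee1$ of \cite{DM}. Let $q_+=q_+(H)\ge2$ be the upper endpoint for the family $\{t\gm(1+t^2H)^{-1}\}_{t>0}$. Write $p^*:=np/(n-p)$ if $p<n$, and $p^*:=\infty$ otherwise. By Theorem~\ref{kato}, the Riesz transform $R_H:=\gm H^{-1/2}$ extends boundedly to $L^2$.

\begin{thm}\label{riesz}
Let $n\ge1$ and $0\le V\in L^1_{\rm loc}(\R^n)$. Then $R_H$ is bounded on $L^p$ for all $p\in(p_-,q_+)$, and for no $p>q_+$.
\end{thm}

This improves \cite[Theorem 1.1]{DM}, which requires $n\ge3$, $V\in\mathrm{RH}^q$ with $q\ge\max\{\frac n2,2\}$, and $p\le2q$.

We turn to the boundary value problems. Let $\gt u:=(\partial_tu,\gm u)$. Weak solutions of \eqref{eq} are required to satisfy $u,\gt u\in L^2_{\rm loc}(\R^{1+n}_+)$. With $W(t,x):=(\frac t2,2t)\times B(x,t)$, set
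\[
N_*F(x):=\sup_{t>0}\Big(\fint_{W(t,x)}|F|^2\Big)^{1/2},\qquad SF(x):=\Big(\iint_{|x-y|<t}|F|^2\frac{dt\,dy}{t^{1+n}}\Big)^{1/2}.
\]
We say that $F$ has \emph{trace} $f$ if $\fint_{W(t,x)}|F-f(x)|\to0$ as $t\to0$ for almost every $x$. As in \cite{DM}, the three problems ask for a weak solution $u$ such that
\begin{itemize}
\item[$(\mathcal D)_p$] $N_*u\in L^p$ and $u$ has trace $f$;
\item[$(\mathcal R)_p$] $N_*(\gt u)\in L^p$ and $u$ has trace $f$;
\item[$(\mathcal N)_p$] $N_*(\gt u)\in L^p$ and $\varrho\partial_tu$ has trace $g$.
\end{itemize}

\begin{thm}\label{dir}
If $p_-<p<p_+^*$ and $f\in L^p$, then $(\mathcal D)_p$ has a unique solution, and
\[
\|N_*u\|_p\eqsim\|f\|_p\eqsim\|S(t\gt u)\|_p.
\]
\end{thm}

For $V\not\equiv0$, let $\dot\V^{1,p}:=\{f\in L^1_{\rm loc}:\gm f\in L^p\}$ with norm $\|\gm f\|_p$. Let $\dot\V^{1,p}_0$ be the closure of $\V\cap\dot\V^{1,p}$ in this space. The two spaces coincide under the hypotheses of \cite{DM}, by the density result in Section 2.3 of that paper.

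\begin{thm}\label{reg}
Let $V\not\equiv0$ and $p<q_+(H)$. Suppose that $p\ge2$ or $p>q_+(H^\sharp)'$. If $f\in\dot\V_0^{1,p}$, then $(\mathcal R)_p$ has a unique solution, and
\[
\|N_*(\gt u)\|_p\eqsim\|\gm f\|_p\eqsim\|S(t\gt\partial_tu)\|_p.
\]
\end{thm}

\begin{thm}\label{neu}
If $p_-<p<q_+$ and $g\in L^p$, then $(\mathcal N)_p$ has a solution with
\[
\|N_*(\gt u)\|_p\eqsim\|g\|_p\eqsim\|S(t\gt\partial_tu)\|_p.
\]
Any two solutions differ by a function $f$ of $x$ alone. Moreover, $\gm f=0$ if $p\le2$, or if $V\not\equiv0$ and $\dot\V_0^{1,p}=\dot\V^{1,p}$.
\end{thm}

These results extend \cite[Theorems 1.2 and 1.4]{DM} for $p>1$, and \cite[Theorem 1.3]{DM} for $p\ge2$. We do not extend the results of \cite{DM} for $p\le1$, or for the Regularity problem below the range in Theorem~\ref{reg}.

The method is as follows. We replace averages of $V$ by averages $\kappa_Q$ of $1-(1+\ell(Q)^2H_0)^{-1}1$. Proposition~\ref{FP} shows that these numbers determine the form of $H_0$ up to equivalence. The obstacle to the square root estimate is that $1-(1+t^2H)^{-1}1$ does not vanish. This error needs a Hardy inequality, which is more than a Carleson bound. We collect the errors into a second potential $\widetilde V$, use a $T(b)$ argument to compare its numbers $\kappa_Q$ with those of $V$, and apply Proposition~\ref{FP} to both potentials. For Theorem~\ref{riesz}, the cancellation bound of \cite{DM} is replaced by a comparison with $(1+t^2H)^{-1}1$ outside a small set, which suffices for a sparse bound.

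Section~\ref{s2} contains preliminaries and Section~\ref{s3} the Fefferman--Phong inequality. Theorem~\ref{kato} is proved in Section~\ref{s4}. Section~\ref{s5} treats the critical numbers and Section~\ref{s6} proves Theorem~\ref{riesz}. Sections~\ref{s7} and~\ref{s8} deal with the boundary value problems.

\section{Preliminaries}\label{s2}
In Sections~\ref{s2}--\ref{s4} the set $\Omega$ is arbitrary, and implicit constants depend only on $n,\lambda,\Lambda$. Outside $\Omega$ we extend $\varrho$ by $1$, and we extend $V$, $\A$ and the elements of $\V$ by $0$.

\subsection{Notation}
Let $\D$ be the set of dyadic cubes and $\D_t$ the set of those with side length $t$. Sums over cubes run over $\D$, and sums over scales $s,t$ run over $2^{\mathbb Z}$. A cube $Q$ has centre $x_Q$ and side length $\ell(Q)$. We write $(f)_Q:=\fint_Qf$, $[f]_{Q,r}:=(\fint_Q|f|^r)^{1/r}$ and $\M_rf(x):=\sup_{Q\ni x}[f]_{Q,r}$, the supremum being over all cubes. The dot product on $\C^n$ is bilinear.

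For non-negative sequences, decomposing the level sets of $c$ into maximal cubes gives Carleson's inequality
\begin{equation}\label{carl}
\sum_Q\nu_Qc_Q\le\int\Big(\sup_{x\in P\in\D}\frac1{|P|}\sum_{Q\subseteq P}\nu_Q\Big)\Big(\sup_{x\in Q\in\D}c_Q\Big)dx.
\end{equation}
We call $\nu$ a \emph{Carleson sequence} if $\sum_{Q\subseteq P}\nu_Q\ls|P|$ for all $P\in\D$. In that case $\sum_Q\nu_Q(|f|)_Q^2\ls\|f\|_2^2$. The divergence theorem and the trace inequality give
\begin{equation}\label{trace}
|(\nabla v)_Q|^2\ls\ell(Q)^{-2}[v]_{Q,2}^2+\ell(Q)^{-1}[v]_{Q,2}[\nabla v]_{Q,2}.
\end{equation}

\subsection{Weighted averages}
Fix $N:=3n+6$ and $\omega(x):=c(1+\delta^2|x|^2)^{-N/2}$ with $\int\omega=1$. Then $|\nabla\omega|\le N\delta\omega$. We take $\delta=\delta(n,\lambda,\Lambda)>0$ so small that $|\Delta\omega|\le\frac12\omega$ and the proof of Lemma~\ref{energy} works. Put $\omega_t:=t^{-n}\omega(\cdot/t)$, $\omega_Q:=\omega_{\ell(Q)}(\cdot-x_Q)$, $\omega_Q(E):=\int_E\omega_Q$, and
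\[
\|f\|_{Q,r}:=\Big(\int|f|^r\omega_Q\Big)^{1/r},\qquad\|f\|_Q:=\|f\|_{Q,2}.
\]
Poincar\'e's inequality gives $\int_{2^kQ}|v-(v)_Q|^2\ls2^{k(n+2)}\ell(Q)^2\int_{2^kQ}|\nabla v|^2$. Summing over annuli, we obtain
\begin{equation}\label{poin}
[f]_{3Q,r}\ls\|f\|_{Q,r}\ls\inf_Q\M_rf,\qquad\|v-(v)_Q\|_Q\ls\ell(Q)\inf_Q\M_2(\nabla v).
\end{equation}
We have $\sum_{Q\in\D_t}|Q|\omega_Q\eqsim1$. Since $\omega_s*\omega_t\ls\omega_{s\vee t}$, we also have
\begin{equation}\label{conv}
\sum_{Q\in\D_t}\omega_P(Q)\,\omega_Q\ls\omega_{P'}\qquad(P\in\D),
\end{equation}
where $P'\supseteq P$ is the dyadic cube with side length $\ell(P)\vee t$.

Let $\pi_Qv(x):=(v)_Q+(\nabla v)_Q\cdot(x-x_Q)$ and $\alpha_Q(v):=\ell(Q)^{-1}\|v-\pi_Qv\|_Q$. The next lemma is a form of Dorronsoro's theorem \cite{Do}.

\begin{lem}\label{dor}
If $v\in W^{1,2}(\R^n)$, then $\sum_Q\alpha_Q(v)^2|Q|\ls\|\nabla v\|_2^2$. If $v\in W^{1,2}_{\rm loc}(\R^n)$ and $P\in\D_\ell$, then
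\[
\sum_{Q\subseteq P}\alpha_Q(v)^2|Q|\ls|P|\big(\|\nabla v\|_P^2+\ell^{-2}\|v\|_P^2\big).
\]
\end{lem}
\begin{proof}
Let $\alpha_t(v)^2:=\sum_{Q\in\D_t}\alpha_Q(v)^2|Q|$. Two applications of Poincar\'e's inequality on $2^kQ$ give $\alpha_t(v)\ls t\|\nabla^2v\|_2$, because $N>3n+4$. By \eqref{trace}, also $\alpha_t(v)^2\ls t^{-2}\|v\|_2^2+t^{-1}\|v\|_2\|\nabla v\|_2$. Write $v=\sum_sv_s$ with $\hat v_s$ supported in $\{1\le s|\xi|<2\}$. Then $\alpha_t(v_s)\ls\min\{t/s,(s/t)^{1/2}\}\|\nabla v_s\|_2$, and Schur's test gives the first claim.

For the second, apply the first to $\chi v$, where $\chi$ is a cut-off equal to $1$ on $2P$ and supported in $3P$. If $Q\subseteq P$ has side length $t$, then $\pi_Q((1-\chi)v)=0$ and $\omega_Q\ls(t/\ell)^{N-n}\omega_P$ outside $2P$. Hence $\alpha_Q((1-\chi)v)^2\ls t^{-2}(t/\ell)^{N-n}\|v\|_P^2$, and we sum over $Q$.
\end{proof}

\subsection{Resolvents}
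For $f\in L^2(\R^n)$, let $J_tf:=(1+t^2H)^{-1}(\one_\Omega f)$, and define $J_t^0$ from $H_0$ in the same way. The semigroup of $H_0$ is positive and dominated by $e^{t\Delta}$ \cite[Chapters 2 and 4]{Ou}. So $J_t^0$ has a symmetric kernel with $0\le k_t(x,y)\le G_t(x-y)$, where $G_t$ is the kernel of $(1-t^2\Delta)^{-1}$. Define the $[0,1]$-valued functions
\[
\phi_t(x):=\int k_t(x,y)\,dy,\qquad\theta_t:=1-\phi_t.
\]
Let $X:=L^2(\omega\,dx)$ and $\V_\omega:=\{w:\omega^{1/2}w\in\V\}$.

\begin{lem}\label{energy}
For $f\in X$, $F\in X^{n+1}$ and $t>0$, there is a unique $w\in\V_\omega$ such that
\begin{equation}\label{weak}
\int\varrho w\bar v+t^2\A\gm w\cdot\overline{\gm v}=\int\varrho f\bar v+tF\cdot\overline{\gm v}
\end{equation}
for all $v\in\V$ with bounded support. If $t\le\ell(P)$, then $\|w\|_P+t\|\gm w\|_P\ls\|\phi_t^{1/2}f\|_P+\|F\|_P$.
\end{lem}
\begin{proof}
By truncation, it is equivalent to require \eqref{weak} for all $v\in\omega_P\V_\omega$. Put $\tilde w:=\omega_P^{1/2}w$ and
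\[
e(w)^2:=\|\tilde w\|_2^2+t^2\|\gm\tilde w\|_2^2\eqsim\|w\|_P^2+t^2\|\gm w\|_P^2.
\]
For $v=\omega_Pw$, the left side of \eqref{weak} has real part at least $(\lambda-C\delta)e(w)^2\ge\frac\lambda2e(w)^2$. So the Lax--Milgram lemma applies. For $h\in L^2$, the Cauchy--Schwarz inequality and the symmetry of $k_t$ give
\[
|\langle h,\tilde w\rangle|^2\le\langle J_t^0h,h\rangle e(w)^2\le\|\phi_t^{1/2}h\|_2^2\,e(w)^2.
\]
This is the dual form of the landscape inequality of \cite{ADFJM}. Taking $h=\omega_P^{1/2}\varrho f$ proves the estimate.
\end{proof}

Taking $F=0$ extends $J_t$ to $X$, which contains the affine functions, and $J_t^01=\phi_t$. If $u\in\V_\omega$, then $u-J_tu$ solves \eqref{weak} with $f=0$ and $F=t\A\gm u$. Thus, for $t\le\ell(P)$,
\begin{equation}\label{res}
\|J_tf\|_P+t\|\gm J_tf\|_P\ls\|f\|_P,\qquad\|u-J_tu\|_P+t\|\gm J_tu\|_P\ls t\|\gm u\|_P.
\end{equation}
The same bounds hold in $L^2$. We use the resolvent identity in the form
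\begin{equation}\label{rid}
(1-J_s)J_t=(s/t)^2J_s(1-J_t).
\end{equation}

\section{A Fefferman--Phong inequality for arbitrary potentials}\label{s3}
For $Q\in\D$, define
\[
\kappa_Q:=\int\theta_{\ell(Q)}\,\omega_Q\in[0,1].
\]
Part (i) below shows that $\kappa_Q$ is a normalised capacity in the spirit of Maz'ya \cite{Ma}.

\begin{lem}\label{cap}
Let $P\in\D_\ell$.
\begin{enumerate}
\item[(i)] Every $g\in\V_\omega$ satisfies $\kappa_P\ls\|1-g\|_P^2+\ell^2\|\gm g\|_P^2$. The reverse inequality holds for $g=\phi_\ell$ and for $g=J_\ell1$.
\item[(ii)] We have $\sum_{t\le\ell}\big(\int\phi_t\theta_t\omega_P+t^2\|\gm J_t1\|_P^2\big)\ls1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $t\le\ell$. The equation for $\phi_t$ is $t^2\int\gm\phi_t\cdot\gm v=\int\theta_tv$ for $v\in\omega_P\V_\omega$. Taking $v=\omega_P\phi_t$ and integrating by parts gives
\[
t^2\|\gm\phi_t\|_P^2=\int\phi_t\theta_t\omega_P-\frac{t^2}2\int(1-\phi_t^2)\Delta\omega_P.
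\]
Also, $J_t1-\phi_t$ solves \eqref{weak} with $f=\theta_t$ and $F=-t\A\gm\phi_t$. Hence Lemma~\ref{energy} gives
\begin{equation}\label{phi}
t^2\|\gm\phi_t\|_P^2+t^2\|\gm J_t1\|_P^2+\|J_t1-\phi_t\|_P^2\ls\int\phi_t\theta_t\omega_P+\frac{t^2}{\ell^2}\int\theta_t\omega_P.
\end{equation}
With $t=\ell$, this proves the reverse inequalities in (i). Taking $v=\omega_Pg$ instead gives
\[
\kappa_P=\int\theta_\ell(1-g)\omega_P+\ell^2\!\int\gm\phi_\ell\cdot\gm g\,\omega_P+\ell^2\!\int(g-1)\nabla\phi_\ell\cdot\nabla\omega_P+\ell^2\!\int\theta_\ell\Delta\omega_P.
\]
The last term is at most $\kappa_P/2$. The others are $\ls\kappa_P^{1/2}(\|1-g\|_P+\ell\|\gm g\|_P)$. This proves (i).

By \eqref{rid}, $\phi_t-\phi_{2t}=\frac34J_t^0\theta_{2t}\ge0$. So $\theta_t\le\theta_{2t}$ and $J_t^0\theta_t\le\frac43(\phi_t-\phi_{2t})$. The bound $k_t\le G_t$ gives $|J_t^0\omega_P-\phi_t\omega_P|\ls(t/\ell)\omega_P$. By symmetry of $k_t$,
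\[
\int\phi_t\theta_t\omega_P\le\frac43\int(\phi_t-\phi_{2t})\omega_P+C\frac t\ell.
\]
The sum over $t\le\ell$ telescopes, and (ii) follows from \eqref{phi}.
\end{proof}

For $V\equiv0$, the bound ``$\gtrsim$'' in the next result is a capacitary Hardy inequality. Inequalities of this kind, with weights built from the Dirichlet resolvent, were recently obtained by Hara \cite{Ha1,Ha2}, following work of Chen, Xiao, Yang, Yuan and Zhang cited in \cite{Ha1}. We need both directions, for all potentials.

\begin{prop}\label{FP}
For all $u\in\V$,
\[
\|\gm u\|_2^2\eqsim\|\nabla u\|_2^2+\sum_Q\kappa_Q^2\,\ell(Q)^{-2}\|u\|_Q^2|Q|.
\]
\end{prop}
\begin{proof}
\emph{Step 1.} We prove the commutator estimate
\begin{equation}\label{comm}
\sum_tt^{-2}\|(u-J_t^0u)-\theta_tu\|_2^2=\sum_tt^{-2}\|J_t^0u-\phi_tu\|_2^2\ls\|\nabla u\|_2^2.
\end{equation}
On $Q\in\D_t$ we have
\[
J_t^0u-\phi_tu=(J_t^0-\phi_t)(u-\pi_Qu)+(\nabla u)_Q\cdot m_t,\qquad m_t(x):=\int k_t(x,y)(y-x)\,dy.
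\]
The Cauchy--Schwarz inequality gives $|m_t|^2\ls t^2\phi_t$. As $G_t$ is even, replacing $k_t$ by the non-negative kernel $G_t-k_t$ only changes the sign of $m_t$. So also $|m_t|^2\ls t^2\theta_t$, and therefore $|m_t|^2\ls t^2\phi_t\theta_t$. By Lemma~\ref{cap}(ii), $t^{-2}\int_Q|m_t|^2$ is a Carleson sequence. Together with \eqref{res} and Lemma~\ref{dor}, this proves \eqref{comm}.

\emph{Step 2.} We prove ``$\ls$''. The spectral theorem, \eqref{comm} and domination give
\[
\|\gm u\|_2^2\eqsim\sum_tt^{-2}\|e^{-t^2H_0}(u-J_t^0u)\|_2^2\ls\|\nabla u\|_2^2+\sum_tt^{-2}\|e^{t^2\Delta}(\theta_t|u|)\|_2^2.
\]
For $h\ge0$ we have $\|e^{t^2\Delta}h\|_2^2\ls\sum_{Q\in\D_t}(h)_Q^2|Q|$. Moreover,
\[
(\theta_t|u|)_Q\ls t\alpha_Q(u)+\kappa_Q\sup_Q|\pi_Qu|\ls t\alpha_Q(u)+\kappa_Q\|u\|_Q.
\]
We conclude by Lemma~\ref{dor}.

\emph{Step 3.} We prove ``$\gtrsim$''. Replacing $u$ by $|u|$ in the sum, we may assume that $u\ge0$. Let $P\in\D_t$, $\pi:=\pi_Pu$ and $x\in P$. Since $-\pi\le u-\pi$,
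\[
t|\nabla\pi|\ls\fint_{B(x,t)}(\pi(x)-\pi(y))_+\,dy\ls|\pi(x)|+t\alpha_P(u).
\]
Hence $\|u\|_P\ls|\pi(x)|+t\alpha_P(u)$ for every $x\in P$. Multiplying by $\theta_t(x)$ and averaging gives
\[
[\theta_t]_{P,2}\|u\|_P\ls[\theta_tu]_{P,2}+t\alpha_P(u).
\]
For $Q\in\D_t$, Jensen's inequality gives $\kappa_Q^2\ls\sum_{P\in\D_t}\omega_P(Q)[\theta_t]_{P,2}^2$. By \eqref{conv},
\[
\sum_{Q\in\D_t}\kappa_Q^2\|u\|_Q^2|Q|\ls\sum_{P\in\D_t}[\theta_t]_{P,2}^2\|u\|_P^2|P|\ls\|\theta_tu\|_2^2+t^2\sum_{P\in\D_t}\alpha_P(u)^2|P|.
\]
Divide by $t^2$ and sum. The result follows from Lemma~\ref{dor}, \eqref{comm} and the spectral bound $\sum_tt^{-2}\|u-J_t^0u\|_2^2\ls\|\gm u\|_2^2$.
\end{proof}

\section{The square root estimate and Theorem \ref{kato}}\label{s4}
By \eqref{ell} and \eqref{res}, $H$ is injective and sectorial of an angle less than $\pi$. Also $H^*=\bar\varrho H^\sharp\bar\varrho^{-1}$. If $t\le s\le2t$, then \eqref{rid} shows that $J_s$ and $1-J_s$ are obtained from $J_t$ and $1-J_t$ by applying uniformly bounded functions of $H$. It therefore suffices to prove quadratic estimates for dyadic $t$.

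\subsection{The functional calculus}
This part follows the $T(b)$ argument for square functions in \cite{CJS,Se}, with Lemma~\ref{cap}(ii) as the new input.

\begin{lem}\label{hinf}
The operator $H$ satisfies quadratic estimates and has a bounded $H^\infty$-calculus.
\end{lem}
\begin{proof}
Let $\Theta_t:=t\gm J_t$. By \eqref{res}, $\|(1-J_t)J_tf\|_2\ls\|\Theta_tf\|_2$. By McIntosh's theorem \cite{Mc}, upper quadratic estimates for $H$ and $H^*$ imply both conclusions. As $H^\sharp$ also satisfies \eqref{ell}, it suffices to show that $\sum_t\|\Theta_tf\|_2^2\ls\|f\|_2^2$.

Let $E_tf:=(\varrho f)_Q/(\varrho)_Q$ on $Q\in\D_t$, and $d_s:=E_sf-E_{2s}f$. These adapted martingale differences satisfy $E_tf=\sum_{s\ge t}d_s$, $f=\sum_sd_s$ and $\sum_s\|d_s\|_2^2\ls\|f\|_2^2$ \cite{CJS}. Write
\[
\Theta_tf=\sum_{s<t}\Theta_td_s+\sum_{s\ge t}\big(\Theta_td_s-(\Theta_t1)d_s\big)+(\Theta_t1)E_tf.
\]
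As $\varrho d_s$ has mean zero on the cubes of $\D_{2s}$, we have
\[
\lambda\|\Theta_td_s\|_2^2\le|\langle\varrho d_s,J_td_s\rangle|\ls s\|d_s\|_2\|\nabla J_td_s\|_2.
\]
So $\|\Theta_td_s\|_2\ls(s/t)\|d_s\|_2$. As $d_s$ is constant on the cubes of $\D_s$, for $s\ge t$ we get from \eqref{res} that
\[
\|\Theta_td_s-(\Theta_t1)d_s\|_2^2\ls\sum_{Q\in\D_t}|Q|\|d_s-(d_s)_Q\|_Q^2\ls\int\|d_s(\cdot+y)-d_s\|_2^2\,\omega_t(y)\,dy\ls\frac ts\|d_s\|_2^2.
\]
Schur's test handles the two sums. The last term is controlled because $\int_Q|\Theta_{\ell(Q)}1|^2$ is a Carleson sequence, by Lemma~\ref{cap}(ii).
\end{proof}

\subsection{The principal part}
For $Q\in\D_t$, define the following functions on $Q$:
\[
\beta_Q:=1-J_t1,\qquad\gamma_Q:=t^{-1}(1-J_t)(\,\cdot-x_Q),\qquad\Pi_Qv:=t^{-1}(v)_Q\beta_Q+\gamma_Q\cdot(\nabla v)_Q.
\]
Thus $\Pi_Qv=t^{-1}(1-J_t)\pi_Qv$. By \eqref{res} and Lemma~\ref{cap}(i),
\begin{equation}\label{pp}
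[\beta_Q]_{Q,2}^2\ls\kappa_Q,\qquad[\gamma_Q]_{Q,2}\ls1,\qquad[t^{-1}(v-J_tv)-\Pi_Qv]_{Q,2}\ls\alpha_Q(v).
\end{equation}
Let $P\in\D_\ell$ and $g:=J_\ell1$. For $t\le\ell$, \eqref{rid} and Lemma~\ref{cap}(i) give $t^{-1}\|g-J_tg\|_P\ls t\ell^{-2}\kappa_P^{1/2}$. Applying Lemma~\ref{dor} to $g-1$, we find that
\begin{equation}\label{test}
\int_P|\nabla g|^2+\sum_{Q\subseteq P}\Big(\alpha_Q(g)^2|Q|+\int_Q|\Pi_Qg|^2\Big)\ls\ell^{-2}\kappa_P|P|.
\end{equation}
The next proof is the stopping time argument of \cite{AHLMT}, with $g$ as a second test function.

\begin{lem}\label{Tb}
There is $\eps=\eps(n,\lambda,\Lambda)>0$ such that, with $\G:=\{Q\in\D:\kappa_Q\le\eps^2\}$,
\[
\nu_Q:=\one_\G(Q)\int_Q\big(|\beta_Q|^2+|\gamma_Q|^2\big)
\]
is a Carleson sequence.
\end{lem}
\begin{proof}
\emph{Step 1.} In this step the constants are independent of $\eps\in(0,1)$. Let $P\in\G\cap\D_\ell$ and let $\xi\in\C^n$ be a unit vector. Put $h(x):=\chi(x)\,\bar\xi\cdot(x-x_P)$, with $\chi$ as in Lemma~\ref{dor}. By Lemma~\ref{cap}(i), the function $\phi_\ell h\in\V$ satisfies $\|\gm(\phi_\ell h)\|_2^2\ls|P|$ and $\|\phi_\ell h-h\|_2^2\ls\eps^2\ell^2|P|$. Let $f:=J_{\eps\ell}(\phi_\ell h)$. By \eqref{res} and \eqref{rid},
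\[
\|f-h\|_2^2\ls\eps^2\ell^2|P|,\qquad\|\nabla f\|_2^2\ls|P|,\qquad t^{-2}\|f-J_tf\|_2^2\ls t^2(\eps\ell)^{-2}|P|.
\]
Then \eqref{trace} gives $|(\nabla f)_P-\bar\xi|\ls\eps^{1/2}$. With $g=J_\ell1$, it follows from \eqref{pp}, \eqref{test} and Lemma~\ref{dor} that
\begin{equation}\label{test2}
\sum_{Q\subseteq P}\int_Q\big(|\Pi_Qf|^2+\ell^2|\Pi_Qg|^2\big)\ls\eps^{-2}|P|.
\end{equation}
The function $Z:=|\nabla f|+\ell^{-1}|f|+\eps^{-1}(|g-1|+\ell|\nabla g|)$ satisfies $[Z]_{P,2}\le C_0$, where $C_0\ge1$ is independent of $\eps$. Set $K:=8C_0^2$. Fix $\eps\le(4K)^{-2}$ so small that $\Re\xi\cdot(\nabla f)_P\ge\frac34$.

\emph{Step 2.} Select the maximal dyadic cubes $I\subset P$ for which $\Re\xi\cdot(\nabla f)_I<\frac12$ or $(Z)_I>K$. Let $E$ be the part of $P$ that they do not cover. The union $U$ of the selected cubes with $(Z)_I>K$ has measure at most $C_0^2K^{-2}|P|$, so $\int_UZ\le|P|/8$. Therefore
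\[
\tfrac34|P|\le\Re\int_P\xi\cdot\nabla f\le\tfrac12|P|+\tfrac18|P|+C_0|P|^{1/2}|E|^{1/2}.
\]
This gives $|E|\ge(8C_0)^{-2}|P|$.

Let $\Gamma_\xi:=\{\gamma\in\C^n:|\gamma-|\gamma|\xi|\le|\gamma|/(4K)\}$. Suppose that $Q\subseteq P$ lies in no selected cube, and consider a point of $Q$ where $\gamma_Q\in\Gamma_\xi$. With $\tilde\beta:=\ell|\beta_Q|/\ell(Q)$, the definition of $\Pi_Q$ gives
\[
\tfrac14|\gamma_Q|\le|\gamma_Q\cdot(\nabla f)_Q|\le|\Pi_Qf|+K\tilde\beta,\qquad\tfrac12\tilde\beta\le\ell|\Pi_Qg|+K\eps|\gamma_Q|.
\]
Since $2K^2\eps\le\frac18$, it follows that $|\beta_Q|+|\gamma_Q|\ls|\Pi_Qf|+\ell|\Pi_Qg|$ at that point.

\emph{Step 3.} Define $\nu_Q^\xi$ like $\nu_Q$, but integrate only where $\gamma_Q\in\Gamma_\xi$, and keep only finitely many generations of cubes. Then $\Xi:=\sup_P|P|^{-1}\sum_{Q\subseteq P}\nu^\xi_Q$ is finite by \eqref{pp}. By passing to maximal subcubes in $\G$, we may restrict the supremum to $P\in\G$. Step 2 and \eqref{test2} give $\Xi\le C+(1-(8C_0)^{-2})\Xi$, so $\Xi\ls1$. Finitely many cones $\Gamma_\xi$ cover $\C^n$, and the lemma follows.
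\end{proof}

\subsection{An auxiliary potential}
The term $t^{-1}(v)_Q\beta_Q$ carries a factor $t^{-1}$ that a Carleson bound cannot absorb. The following lemma is the main step.

\begin{lem}\label{hardy}
For all $u\in\V$, we have $\sum_{Q\in\G}\ell(Q)^{-2}[\beta_Q]_{Q,2}^2\int_Q|u|^2\ls\|\gm u\|_2^2$.
\end{lem}
\begin{proof}
For a finite set $\mathcal F\subset\G$, consider the bounded potential
\[
\widetilde V:=\sum_{Q\in\mathcal F}\ell(Q)^{-2}[\beta_Q]_{Q,2}^2\one_Q.
\]
Let $\tilde\kappa_Q$ be the numbers of Section~\ref{s3} for $-\Delta+\widetilde V$ on $\R^n$. Write $Q^{(j)}$ for the $j$th dyadic ancestor of $Q$. We claim that
\begin{equation}\label{compare}
\tilde\kappa_Q\ls\sum_{j\ge0}4^{-j}\kappa_{Q^{(j)}}.
\end{equation}

Fix $\ell$, and let $g:=J_\ell1$ and $P\in\D_\ell$. For $Q\in\mathcal F$ with $Q\subseteq P$ and $t=\ell(Q)$, we have
\[
t^{-1}[g]_{Q,2}\ls t^{-1}|(g)_Q|+|(\nabla g)_Q|+\alpha_Q(g),\qquad t^{-1}(g)_Q\beta_Q=\Pi_Qg-\gamma_Q\cdot(\nabla g)_Q.
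\]
Consequently,
\[
t^{-2}[\beta_Q]_{Q,2}^2\int_Q|g|^2\ls\int_Q|\Pi_Qg|^2+\nu_Q|(\nabla g)_Q|^2+\alpha_Q(g)^2|Q|.
\]
By Lemma~\ref{Tb} and \eqref{test}, the sum over these cubes is $\ls\ell^{-2}\kappa_P|P|$. For the ancestors of $P$ we use \eqref{pp} and $[g]_{P,2}\ls1$. Altogether,
\[
\ell^2\fint_P\widetilde V|g|^2\ls\sum_{j\ge0}4^{-j}\kappa_{P^{(j)}}.
\]
Now let $Q\in\D_\ell$. Multiply by $\omega_Q(P)$, sum over $P\in\D_\ell$ and use \eqref{conv}. This bounds $\ell^2\|\widetilde V^{1/2}g\|_Q^2$ by the right side of \eqref{compare}. Lemma~\ref{cap}(i), applied first to $\widetilde V$ and then to $V$, gives
\[
\tilde\kappa_Q\ls\|1-g\|_Q^2+\ell^2\|\nabla g\|_Q^2+\ell^2\|\widetilde V^{1/2}g\|_Q^2\ls\kappa_Q+\ell^2\|\widetilde V^{1/2}g\|_Q^2.
\]
This proves \eqref{compare}.

It follows that $\tilde\kappa_Q^2\ls\sum_j8^{-j}\kappa_{Q^{(j)}}^2$. By \eqref{conv},
\[
\sum_{Q:\,Q^{(j)}=P}\ell(Q)^{-2}\|u\|_Q^2|Q|\ls4^j\ell(P)^{-2}\|u\|_P^2|P|.
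\]
We apply Proposition~\ref{FP} to $\widetilde V$ and then to $V$:
\begin{align*}
\int\widetilde V|u|^2&\ls\|\nabla u\|_2^2+\sum_Q\tilde\kappa_Q^2\ell(Q)^{-2}\|u\|_Q^2|Q|\\
&\ls\|\nabla u\|_2^2+\sum_P\kappa_P^2\ell(P)^{-2}\|u\|_P^2|P|\ls\|\gm u\|_2^2.
\end{align*}
The constants do not depend on $\mathcal F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kato}]
Let $u\in\V$ and $Q\in\D_t$. If $Q\notin\G$, then $[u-J_tu]_{Q,2}\ls\|u\|_Q\ls\kappa_Q\|u\|_Q$. If $Q\in\G$, then \eqref{pp} gives
\[
t^{-2}\int_Q|u-J_tu|^2\ls\alpha_Q(u)^2|Q|+\nu_Q|(\nabla u)_Q|^2+t^{-2}[\beta_Q]_{Q,2}^2\int_Q|u|^2.
\]
Proposition~\ref{FP} and Lemmas~\ref{dor}, \ref{Tb} and~\ref{hardy} yield $\sum_tt^{-2}\|u-J_tu\|_2^2\ls\|\gm u\|_2^2$. By Lemma~\ref{hinf}, for $u\in\mathsf D(H)$,
\[
\|H^{1/2}u\|_2^2\eqsim\int_0^\infty\|tHJ_tu\|_2^2\frac{dt}t\ls\|\gm u\|_2^2.
\]
Since $\mathsf D(H)$ is dense in $\V$, this extends to $u\in\V$. The same holds for $H^\sharp$, and so
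\begin{equation}\label{form}
\langle\A\gm u,\gm v\rangle=\langle\varrho H^{1/2}u,(H^\sharp)^{1/2}v\rangle\qquad(u,v\in\V).
\end{equation}
Taking $v=u$ gives $\|\gm u\|_2\ls\|H^{1/2}u\|_2$. As $\mathsf D(H)$ is a core for $H^{1/2}$, we get $\mathsf D(H^{1/2})=\V$.
\end{proof}

\section{Critical numbers and off-diagonal estimates}\label{s5}
From now on $\Omega=\R^n$. Constants may also depend on the exponents and on the uniform bounds that define $p_\pm$ and $q_+$. The arguments in this section follow \cite[Chapters 4, 6 and 7]{AE}. We include them to check that they need no hypothesis on $V$ or $n$.

The energy argument of Lemma~\ref{energy}, with an exponential weight, gives the usual Gaffney estimate
\begin{equation}\label{gaf}
\|\one_EJ_t\one_F\|_{2\to2}+\|\one_Et\gm J_t\one_F\|_{2\to2}\ls e^{-c\dist(E,F)/t}.
\end{equation}

\begin{lem}\label{crit}
We have $p_-<2<p_+$, $q_+^*\le p_+$ and $p_-(H)'=p_+(H^\sharp)$. Let $P$ be a cube and $t\le\ell(P)$.
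\begin{enumerate}
\item[(i)] If $p_-<r<p_+$, then $\|J_tf\|_{P,r}\ls\|f\|_{P,r}$. If $2\le r<q_+$, then $\|t\gm J_tf\|_{P,r}\ls\|f\|_{P,r}$.
\item[(ii)] If $p_-<r_0\le2\le r<p_+$, then there is $m$, independent of $P$ and $t$, such that $[J_t^kf]_{P,r}\ls_k\|f\|_{P,r_0}$ for $k\ge m$ and $t\ge\ell(P)/2$. If $r<q_+$, the same holds for $t\gm J_t^k$.
\end{enumerate}
\end{lem}
\begin{proof}
Say that $T_t$ has type $(r_0,r)$ if
\[
\|\one_QT_t\one_{Q'}\|_{r_0\to r}\ls t^{n/r-n/r_0}e^{-c\dist(Q,Q')/t}
\]
for all cubes of side length $t$. Types can be composed, interpolated and dualised. Interpolation with \eqref{gaf} shows that the families in (i) have type $(r,r)$. This implies (i) by Schur's test, because $\omega_P(x)\ls(1+|x-y|/t)^N\omega_P(y)$.

Let $r=2$ or $2<r<q_+$, and let $r\le r_1<r^*$. The Sobolev inequality $[v]_{Q,r_1}\ls t[\nabla v]_{Q,r}+[v]_{Q,2}$ shows that $J_t$ has type $(r,r_1)$, and hence type $(r_1,r_1)$. Together with duality, this gives the relations between the critical numbers.

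For (ii), take $r<\tilde r<p_+$ and $2<r_1<\tilde r\wedge2^*$. Interpolate between the types $(2,r_1)$ and $(\tilde r,\tilde r)$. Each application of $J_t$ then improves an exponent $s\in[2,\tilde r)$ so that $1/s-1/\tilde r$ is multiplied by a fixed factor less than $1$. So all large powers of $J_t$ have type $(2,r)$. By duality they have type $(r_0,2)$, and (ii) follows by composition.
\end{proof}

Fix $\vartheta<\pi$, larger than the angle of $H$ and so close to $\pi$ that $e^{\pm i(\pi-\vartheta)}\varrho$ is strictly accretive. Auxiliary functions below are holomorphic on $\C\setminus(-\infty,0]$ and bounded on $\Sigma:=\{|\arg z|\le\vartheta\}$. All bounds on them refer to $\Sigma$. If $T\in\{1,R_H\}$, $\sigma>0$ and $|\varphi(z)|\le C_\varphi|z|^\sigma$, then
\begin{equation}\label{od}
\|\one_ET\varphi(H)\one_F\|_{2\to2}\ls\int_{\partial\Sigma}|\varphi(z)|e^{-cd|z|^{1/2}}\frac{|dz|}{|z|}\ls C_\varphi d^{-2\sigma},\qquad d:=\dist(E,F)>0.
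\end{equation}
To see this, apply \eqref{gaf} with the rotated $\varrho$ in the Cauchy integral for $\varphi(H)$ or $\gm(z^{-1/2}\varphi)(H)$. One first multiplies $\varphi$ by $z(z+\eps)^{-1}(1+\eps z)^{-1}$ and then lets $\eps\to0$. By Schur's test,
\begin{equation}\label{odw}
\|T\varphi(t^2H)f\|_P\ls\|f\|_P\qquad\text{if }|\varphi(z)|\ls1\wedge|z|^N\text{ and }t\le\ell(P).
\end{equation}

For an integer $m\ge1$, put $\Phi_t:=(1-J_t^m)^{N+1}$ and $\Psi_t:=1-\Phi_t$. Then $\Psi_t$ is a linear combination of powers $J_t^k$ with $k\ge m$. The next lemma is a variant of the Blunck--Kunstmann criterion \cite{BK}.

\begin{lem}\label{extra}
Let $\mathcal Tf(x)=\sup_j\|\mathcal T_jf(x)\|_{\mathcal K}$, where $\mathcal K$ is a Hilbert space and $(\mathcal T_j)$ is a sequence of bounded linear maps $L^2\to L^2(\R^n;\mathcal K)$. Suppose that for each $m$,
\[
\|\one_E\mathcal T\Phi_t(\one_Ff)\|_{L^{2,\infty}}\ls(1+\dist(E,F)/t)^{-n-1}\|f\|_2.
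\]
Then $\|\mathcal Tf\|_p\ls\|f\|_p$ for $p_-<p<2$ and $f\in L^2\cap L^p$.
\end{lem}
\begin{proof}
We use the following case of \cite[Theorem 3.1]{AM}. Let $2<p'<r$ and $w\in L^2$. Suppose that on every cube $Q$ we can write $w=w_1+w_2$ with $[w_1]_{Q,2}\le\inf_QG$ and $[w_2]_{Q,r}\ls\inf_Q\M_2w$. Then $\|w\|_{p'}\ls\|G\|_{p'}$.

It suffices to bound $L:=\sum_j\one_{E_j}\mathcal T_j$ uniformly over finite partitions $(E_j)$ of $\R^n$. Choose $2<s<p'<r<p_+(H^\sharp)$, and let $w:=L^*h$ with $h\in L^2\cap L^{p'}$. For large $m$, Lemma~\ref{crit}(ii) gives $[\Psi_t^*w]_{Q,r}\ls\inf_Q\M_2w$, where $t=\ell(Q)$. Tile $\R^n$ by translates $Q'$ of $Q$. Since $L^{2,\infty}(Q')\subset L^{s'}(Q')$, duality and the hypothesis give
\[
[\Phi_t^*w]_{Q,2}\ls\sum_{Q'}(1+\dist(Q,Q')/t)^{-n-1}[h]_{Q',s}\ls\inf_Q\M_sh.
\]
Hence $\|L^*h\|_{p'}\ls\|\M_sh\|_{p'}\ls\|h\|_{p'}$.
\end{proof}

\section{Riesz transform bounds and Theorem \ref{riesz}}\label{s6}
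For $p>2$, the criterion of \cite{ACDH} is usually verified by means of the conservation property $J_t1=1$. In its absence we use a stopping time in the manner of Lerner \cite{Le} and Bernicot--Frey--Petermichl \cite{BFP}. This allows an exceptional set in each cube.

\begin{proof}[Proof of Theorem \ref{riesz}]
The range $p_-<p<2$ follows from \eqref{od} and Lemma~\ref{extra}. Let $2<p<r<q_+$, and take $m$ from Lemma~\ref{crit}(ii) with $r_0=2$. For non-zero $f\in L^2\cap L^p$, put $u_t:=H^{-1/2}\Phi_tf\in\V$. Then $\gm u_t\to R_Hf$ in $L^2$ as $t\to\infty$. By \eqref{odw},
\begin{equation}\label{ut}
t^{-1}\|u_t\|_P+\|\gm u_t\|_P\ls\|f\|_P\qquad(t\le\ell(P)).
\end{equation}
We claim that each $P\in\D_\ell$ has a subset $E$ with $|E|\le2^{-n-2}|P|$ such that
\begin{equation}\label{claim}
|\gm u_\ell(x)|+[\gm(u_\ell-u_{\ell(Q)})]_{Q,r}\ls\inf_P\M_2f
\end{equation}
whenever $Q\subseteq P$ is dyadic and $x\in Q\setminus E$.

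\emph{Step 1.} We show that the claim suffices. Let $I$ run over the maximal dyadic subcubes of $P$ with $|I\cap E|>2^{-n-1}|I|$. They cover $E$ up to a null set, none is contained in $E$, and $\sum|I|\le|P|/2$. Hence
\[
\one_P\gm u_\ell=F_P+\sum_I\one_I\gm u_{\ell(I)},\qquad[F_P]_{P,r}\ls\inf_P\M_2f,
\]
with $F_P$ supported in $P$. Iterate this, starting from all $P\in\D_\ell$. We get $\gm u_\ell=\sum_{I\in\mathcal S}F_I$ almost everywhere, where the cubes of $\mathcal S$ contain pairwise disjoint subsets of at least half their measure. Therefore
\[
\int|\gm u_\ell||h|\ls\sum_{I\in\mathcal S}|I|\,[h]_{I,r'}\inf_I\M_2f\ls\int\M_2f\,\M_{r'}h\ls\|f\|_p\|h\|_{p'}.
\]
Letting $\ell\to\infty$ gives $\|R_Hf\|_p\ls\|f\|_p$.

\emph{Step 2.} We construct $E$. Normalise so that $\inf_P\M_2f=1$. Put $w:=u_\ell$ and $Y:=\one_P\sum_{s\le\ell}|\gm\Psi_\ell u_s|$. By Lemma~\ref{crit}(ii) and \eqref{ut}, $[Y]_{P,r}\ls\sum_{s\le\ell}s/\ell\ls1$.

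We use the weak type bound for $\M_\rho$ in the following local form. If $\|F\|_{Q',\rho}\ls1$ for all dyadic $Q'\supseteq Q$, then $|Q\cap\{\M_\rho F>K\}|\ls K^{-\rho}|Q|$. Thus, for $K\ge1$,
\[
E_0:=\{x\in P:|\gm w|+\M_2(\gm w)+\M_rY>K\}
\]
has measure $\ls K^{-2}|P|$.

Let $L$ be a maximal dyadic cube in $P$ with $\kappa_L\le K^{-2}$. Put $\tau:=\ell(L)$ and $v:=J_\tau1$. Then $[1-v]_{L,2}\ls K^{-1}$ by Lemma~\ref{cap}(i). Using Lemma~\ref{crit}(i) as well, we see that
\[
E_L:=\{x\in L:\M_1(\one_L(1-v))>\tfrac12\ \text{ or }\ \M_r(|1-v|+\tau|\gm v|)>K\}
\]
has measure $\ls K^{-2}|L|$. Let $E:=E_0\cup\bigcup_LE_L$, and fix $K$ so large that $|E|\le2^{-n-2}|P|$. Constants may now depend on $K$.

\emph{Step 3.} We prove \eqref{claim}. Let $s:=\ell(Q)$. We have $u_\ell-u_s=\Psi_sw-\Psi_\ell u_s$, and the second term is controlled by $\M_rY(x)$. Put $\mu_Q:=[\gm\Psi_s1]_{Q,r}$. By Lemma~\ref{crit}(ii) and \eqref{poin}, $\mu_Q\ls s^{-1}$ and
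\[
[\gm\Psi_sw]_{Q,r}\ls s^{-1}\|w-(w)_Q\|_Q+|(w)_Q|\mu_Q\ls1+|(w)_Q|\mu_Q.
\]
It remains to show that $|(w)_Q|\mu_Q\ls1$. For any dyadic $Q'\ni x$ with $(w)_{Q'}\ne0$, Lemma~\ref{cap}(i) with $g=w/(w)_{Q'}$ and \eqref{poin} give
\begin{equation}\label{locFP}
\kappa_{Q'}^{1/2}|(w)_{Q'}|\ls\ell(Q')\M_2(\gm w)(x)\ls\ell(Q').
\end{equation}
This settles the case $\kappa_Q>K^{-2}$.

Otherwise $Q$ lies in one of the cubes $L$. If $L=P$, then $|(w)_L|\ls\tau$ by \eqref{ut}. If $L\ne P$, then \eqref{locFP} gives the same bound for the parent of $L$. In both cases, telescoping with Poincar\'e's inequality gives $|(w)_Q|\ls\tau$. Next, $|(v)_Q|\ge\frac12$ and
\[
(v)_Q\Psi_s1=v-\Psi_s(v-(v)_Q)-\Phi_sv.
\]
By \eqref{rid}, $\Phi_sv=(s/\tau)^2J_s\,\mathsf q(J_s)(1-v)$ for a fixed polynomial $\mathsf q$. So Lemma~\ref{crit} and \eqref{poin} give
\[
\mu_Q\ls\M_r(\gm v)(x)+s\tau^{-2}\M_r(1-v)(x)\ls\tau^{-1}.
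\]
This proves \eqref{claim}.

\emph{Step 4.} Suppose that $R_H$ is bounded on $L^p$ for some $p>q_+$. Since $q_+<q_+^*\le p_+$, we can choose $q_+<r<p\wedge p_+$. In the formula
\[
tH^{1/2}J_t=\frac2\pi\int_0^\infty\frac ts(1-J_s)J_t\frac{ds}s,
\]
the integrand has norm $\ls\frac ts\wedge\frac st$ on $L^r$, by \eqref{rid}. So $t\gm J_t=R_H\,tH^{1/2}J_t$ is uniformly bounded on $L^r$. This contradicts $r>q_+$.
\end{proof}

\section{Estimates for Poisson semigroup solutions}\label{s7}
Let $\mathsf P_t:=e^{-tH^{1/2}}$. For $f\in L^2$, the function $u(t):=\mathsf P_tf$ is smooth with values in $\V$ and satisfies $\partial_t^2u=Hu$. So it is a weak solution of \eqref{eq}. Let $Q(t,x)$ be the dyadic cube containing $x$ with side length in $[t,2t)$, and put
\[
\widetilde SF(x)^2:=\int_0^\infty\|F(t)\|_{Q(t,x)}^2\frac{dt}t.
\]
Then $SF+N_*F\ls\widetilde SF$, and $N_*F(x)\ls\sup_t\|F(t)\|_{Q(t,x)}$.

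\begin{lem}\label{sq}
Let $2\le p<p_+^*$ and $|\psi(z)|\ls|z|^{1/2}\wedge|z|^{-1}$. Then, for $f\in L^2\cap L^p$,
\[
\|\widetilde S(\psi(t^2H)f)\|_p+\|\widetilde S(t\gm J_tf)\|_p\ls\|f\|_p.
\]
\end{lem}
\begin{proof}
The case $p=2$ follows from Theorem~\ref{kato} and Fubini's theorem. Let $p>2$, and let $h\ge0$ have norm $1$ in $L^{(p/2)'}$. We estimate $\int(\widetilde SF)^2h\eqsim\iint|F|^2(\omega_t*h)\,dx\,dt/t$.

First let $T_t=t\gm J_t$, or $T_t=\eta(t^2H)$ with $|\eta(z)|\ls|z|^N\wedge|z|^{-1}$. For $P',P''\in\D_\ell$, the quadratic estimate, \eqref{gaf} and \eqref{od} give
\[
\int_0^\ell\|\one_{P'}T_t\one_{P''}f\|_2^2\frac{dt}t\ls(1+\dist(P',P'')/\ell)^{-4N}\|\one_{P''}f\|_2^2.
\]
By Schur's test, $\int_0^\ell\|T_tf\|_P^2\,dt/t\ls\|f\|_P^2$ for $P\in\D_\ell$. By \eqref{conv}, the numbers $c_Q:=|Q|\int_{\ell(Q)/2}^{\ell(Q)}\|T_tf\|_Q^2\,dt/t$ therefore satisfy $\sum_{Q\subseteq P}c_Q\ls|P|\inf_P(\M_2f)^2$. So \eqref{carl} gives
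\begin{equation}\label{cq}
\sum_Qc_Q\inf_Q\M_\rho h\ls\|f\|_p^2\qquad(1\le\rho<(p/2)').
\end{equation}
With $\rho=1$, this proves $\|\widetilde S(T_tf)\|_p\ls\|f\|_p$.

Now choose $2<r<p\wedge p_+$ and $p<\tilde p<\infty$ with $e:=n/r-n/\tilde p<1$. Take $m$ from Lemma~\ref{crit}(ii). Let $\eta(z):=cz^N(1+z)^{-N-m-2}$, with $\int_0^\infty\eta(s^2)\,ds/s=1$. Then
\[
\psi(t^2H)f=\eta_0(t^2H)f+\int_1^\infty J_{\sigma t}^m\,\eta_\sigma(\sigma^2t^2H)f\,\frac{d\sigma}{\sigma^2},
\]
where $\eta_0(z):=\psi(z)\int_0^1\eta(\sigma^2z)\,d\sigma/\sigma$ and $\eta_\sigma(z):=\sigma\psi(z/\sigma^2)(1+z)^m\eta(z)$. All of these are $\ls|z|^N\wedge|z|^{-1}$, uniformly in $\sigma$. The first term was treated above.

For the others, let $\rho:=(\tilde p/2)'$. If $s\eqsim\ell(Q)$, then Young's inequality for $\one_{3Q}h$ and a pointwise bound for the remainder give
\[
[\omega_{s/\sigma}*h]_{Q,(r/2)'}\ls\sigma^{2e}\inf_Q\M_\rho h.
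\]
Substitute $s=\sigma t$, and use H\"older's inequality on each $Q$, Lemma~\ref{crit}(ii) and \eqref{cq}. This yields $\|\widetilde S(J_{\sigma t}^m\eta_\sigma(\sigma^2t^2H)f)\|_p\ls\sigma^e\|f\|_p$, which is integrable against $d\sigma/\sigma^2$.
\end{proof}

\begin{prop}\label{poisson}
Let $f\in L^2\cap L^p$. If $p_-<p<p_+^*$, then
\[
\|N_*(\mathsf P_tf)\|_p\ls\|f\|_p\eqsim\|S(t\gt\mathsf P_tf)\|_p.
\]
If $p_-<p<q_+$, then $\|N_*(R_H\mathsf P_tf)\|_p\ls\|f\|_p$.
\end{prop}
\begin{proof}
\emph{Step 1.} Define $\psi_1,\psi_2,\psi_3$ by
\[
e^{-\sqrt z}=\frac1{(1+z)^2}+\frac{\psi_1(z)}{1+z},\qquad\frac{\psi_1(z)}{\sqrt z}=\psi_2(z)-\frac1{1+z},\qquad\psi_3(z)=\sqrt ze^{-\sqrt z}.
\]
They satisfy the hypothesis of Lemma~\ref{sq}. By \eqref{res} and the density of the range of $H^{1/2}$, we have $\|R_HJ_t^2f\|_Q\ls\|R_Hf\|_Q$ for $t\le\ell(Q)$. So \eqref{res} gives the pointwise bounds
\begin{align*}
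N_*(\mathsf P_tf)&\ls\M_2f+\widetilde S(\psi_1(t^2H)f),\\
N_*(R_H\mathsf P_tf)&\ls\M_2(R_Hf)+\M_2f+\widetilde S(\psi_2(t^2H)f),\\
S(t\gt\mathsf P_tf)&\ls\widetilde S(t\gm J_tf)+\widetilde S(\psi_1(t^2H)f)+\widetilde S(\psi_3(t^2H)f).
\end{align*}
With Lemma~\ref{sq} and Theorem~\ref{riesz}, these prove the upper bounds for $p>2$. For $p=2$ they give the strong bound for $S$ and weak bounds for $N_*$.

\emph{Step 2.} For $p<2$ we apply Lemma~\ref{extra}. Let $T\in\{1,R_H\}$. Let $\mathcal Tf$ be $S(T\varphi(s^2H)f)$ with $\varphi=\psi_3$, or $N_*(T\varphi(s^2H)f)$ with $\varphi(z)=e^{-\sqrt z}$. By Step 1 we may assume that $d:=\dist(E,F)\ge t$. Let $g:=\Phi_t(\one_Ff)$, and let $E'$ be the $d/2$-neighbourhood of $E$. The weak type bound for $\M_2$ and Fubini's theorem give
\[
\|\one_E\mathcal Tg\|_{L^{2,\infty}}^2\ls\|\one_{E'}Tg\|_2^2+\int_0^{d/4}\|\one_{E'}T(\varphi(s^2H)-\varphi(0))g\|_2^2\frac{ds}s+\int_{d/4}^\infty\|\varphi(s^2H)g\|_2^2\frac{ds}s.
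\]
By \eqref{od} and the $H^\infty$-calculus, the three norms on the right are at most $C\|f\|_2$ times $(t/d)^{2N}$, $(s/d)(t/d)^{2N}$ and $(t/s)^{2N}$, respectively. So Lemma~\ref{extra} applies. The strong bounds for $N_*$ at $p=2$, where claimed, follow by Marcinkiewicz interpolation.

\emph{Step 3.} For the lower bound we use the duality argument of \cite[Chapter 17]{AE}. Let $\widetilde H:=\bar\varrho^{-1}H_0$. If $w=(1+t^2\widetilde H)^{-1}h$, then Kato's inequality gives $(\lambda-t^2\Delta)|w|\le\Lambda|h|$. Hence $p_-(\widetilde H)=1$ and $p_+(\widetilde H)=\infty$. Let $h\in L^2\cap L^{p'}$, $u:=\mathsf P_tf$, $v:=e^{-t\widetilde H^{1/2}}h$ and $y(t):=\langle\varrho u(t),v(t)\rangle$. Then
\[
y''=\langle(\A+1)\gm u,\gm v\rangle+2\langle\varrho\partial_tu,\partial_tv\rangle.
\]
By the upper bound for $\widetilde H$,
\[
|\langle\varrho f,h\rangle|=\Big|\int_0^\infty ty''(t)\,dt\Big|\ls\|S(t\gt u)\|_p\|S(t\gt v)\|_{p'}\ls\|S(t\gt u)\|_p\|h\|_{p'}.\qedhere
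\]
\end{proof}

\section{Uniqueness and solvability for Theorems \ref{dir}--\ref{neu}}\label{s8}
We use Caccioppoli's inequality, which follows from \eqref{ell} in the usual way. It implies that $L^2_{\rm loc}$-limits of weak solutions are weak solutions, with convergence of $\gt u$ in $L^2_{\rm loc}$. By difference quotients, it also implies that $\partial_tu$ is a weak solution whenever $u$ is.

\subsection{Uniqueness}
\begin{prop}\label{uniq}
Let $u$ be a weak solution with trace $0$ and $N_*(t^{-j}u)\in L^p$. Suppose that either $j=0$ and $p_-<p<p_+^*$, or $j=1$ and $p_-<p<p_+$. Then $u=0$.
\end{prop}
\begin{proof}
Fix $p_-<r_0<p\wedge2$ and let $Y:=L^{r_0}(\omega\,dx)\supset X$. By Lemma~\ref{crit}(i), each $J_\tau$ extends boundedly to $Y$. For $t\le\ell(P)$,
\begin{equation}\label{growth}
\fint_t^{2t}\|u(s)\|_{P,r_0}^{r_0}ds\ls\int\Big(\fint_{W(t,x)}|u|^{r_0}\Big)\omega_P(x)\,dx\ls_u\big(t^j\ell(P)^{-n/p}\big)^{r_0}.
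\end{equation}
The middle term tends to $0$ as $t\to0$ by dominated convergence, since $r_0<2$ and the trace vanishes. By \eqref{growth}, the odd extension of $u$ in $t$ is a $Y$-valued tempered distribution on $\R$. We denote it by $u$ again.

Write $U[\zeta]:=\int\zeta(t)u(t)\,dt$, and first let $\zeta\in C_c^\infty(0,\infty)$. The $L^2$-average of $u$ on a ball of radius $t/4$ centred at height $t$ is $\ls_ut^{j-n/p}$, so $U[\zeta]\in X$. The equation gives $\gm^*\A\gm U[\zeta]=\varrho U[\zeta'']$ weakly. Then $U[\zeta]\in\V_\omega$ by Caccioppoli's inequality, and the uniqueness in Lemma~\ref{energy} yields
\[
U[\zeta]=J_\tau U[\zeta+\tau^2\zeta'']\qquad(\tau>0).
\]
If $\zeta\in C_c^\infty(\R)$ is odd, apply this to $\zeta(t)\chi(t/\eps)$, where $\chi$ is smooth, vanishes for $t\le1$ and equals $1$ for $t\ge2$. Since $\zeta(0)=0$, the terms containing derivatives of $\chi$ are $O(\fint_\eps^{2\eps}\|u(s)\|_Y\,ds)$, and so tend to $0$. For even $\zeta$, both sides vanish. Thus $u=J_\tau(u+\tau^2\partial_t^2u)$ on $\R$.

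Take $\tau=1$ and the Fourier transform in $t$. This gives $(1-(1-\xi^2)J_1)\hat u=0$. For $\xi\ne0$, the operator in brackets has the inverse $1+(\xi^{-2}-1)J_{1/|\xi|}$ on $Y$, which is smooth in $\xi$. So $\hat u$ is supported at the origin, and $u$ is an odd polynomial in $t$.

Suppose that $u\ne0$, and let $t^ku_k$ be its leading term, so that $k\ge1$. Then $u_k=J_\tau u_k$ for all $\tau$. Let $P$ be centred at $0$ with side length $\tau\ge1$. By \eqref{growth}, $\|u_k\|_{P,r_0}\ls_u\tau^{j-1-n/p}$. For $2\le r<p_+$, Lemma~\ref{crit}(ii) now gives
\[
\|u_k\|_{L^r(P)}\ls_u\tau^{n/r+j-1-n/p}.
\]
The exponent is negative when $r$ is close to $p_+$. Letting $\tau\to\infty$ gives $u_k=0$, a contradiction.
\end{proof}

\subsection{The Dirichlet problem}
\begin{proof}[Proof of Theorem \ref{dir}]
If $f\in C_c^\infty$, then $\|\mathsf P_tf-f\|_2\ls t\|H^{1/2}f\|_2$. So $\widetilde S(\one_{t<1}(\mathsf P_tf-f))$ is finite almost everywhere, and $\mathsf P_tf$ has trace $f$.

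For $f\in L^p$, choose $f_k\in C_c^\infty$ converging to $f$ in $L^p$. By Proposition~\ref{poisson}, the functions $\mathsf P_tf_k$ converge to a weak solution $u$ in the norms $\|N_*(\cdot)\|_p$ and $\|S(t\gt\,\cdot)\|_p$, and the estimates pass to the limit. Almost everywhere,
\[
\limsup_{t\to0}\fint_{W(t,x)}|u-f(x)|\le N_*(u-\mathsf P_tf_k)(x)+|f-f_k|(x).
\]
So $u$ has trace $f$, and in particular $|f|\le N_*u$. Uniqueness is Proposition~\ref{uniq} with $j=0$.
\end{proof}

\subsection{The Regularity and Neumann problems}
\begin{proof}[Proof of Theorems \ref{reg} and \ref{neu}]
\emph{Step 1.} We solve $(\mathcal N)_p$. The fields $\gt u$, with $u$ a weak solution, form a closed subspace of $L^2_{\rm loc}$. Indeed, Poincar\'e's inequality controls $u$ up to a constant. That constant is controlled by $V^{1/2}u$ if $V\not\equiv0$, and it may be subtracted if $V\equiv0$.

For $h$ in the range of $H^{1/2}$, the field $F_h:=(\mathsf P_th,-R_H\mathsf P_th)$ equals $\gt(-\mathsf P_tH^{-1/2}h)$. By density, $F_h$ belongs to the above subspace for all $h\in L^2$. By Proposition~\ref{poisson}, the map $h\mapsto F_h$ extends to $L^p$, with values in the same subspace and $\|N_*F_h\|_p\ls\|h\|_p$. Choose a weak solution $u$ with $\gt u=F_{g/\varrho}$. Then $\partial_tu$ is the solution of $(\mathcal D)_p$ with data $g/\varrho$. Theorem~\ref{dir} supplies the trace and the remaining estimates.

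\emph{Step 2.} We treat $(\mathcal R)_p$. By Lemma~\ref{crit} and Theorems~\ref{kato} and~\ref{riesz}, the hypotheses imply that $p_-<p<p_+$, that $R_H$ is bounded on $L^p$, and that $R_{H^\sharp}$ is bounded on $L^{p'}$. Let $f\in\V\cap\dot\V^{1,p}$. By \eqref{form}, $\langle\varrho H^{1/2}f,h\rangle=\langle\A\gm f,R_{H^\sharp}h\rangle$ for $h\in L^2$. Hence $\|H^{1/2}f\|_p\eqsim\|\gm f\|_p$. The function $u:=\mathsf P_tf$ has trace $f$, and $\gt u=F_{-H^{1/2}f}$. So the estimates follow from Step 1.

For any weak solution $u$ with trace $f$, Poincar\'e's inequality and telescoping give, as in \cite{KP},
\begin{equation}\label{KP}
\Big(\fint_{W(t,x)}|u-f(x)|^2\Big)^{1/2}\ls tN_*(\gt u)(x)
\end{equation}
for almost every $x$ and all $t>0$. Now let $f_k\to f$ in $\dot\V^{1,p}$, with $f_k\in\V\cap\dot\V^{1,p}$. Since $V\not\equiv0$, we have $f_k\to f$ in $L^1_{\rm loc}$, and $\mathsf P_tf_k$ converges in $L^2_{\rm loc}$ to a weak solution $u$. The estimates and \eqref{KP} pass to the limit along a subsequence, so $u$ has trace $f$. By \eqref{KP}, the difference of two solutions satisfies the hypotheses of Proposition~\ref{uniq} with $j=1$. This proves Theorem~\ref{reg}.

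\emph{Step 3.} We finish as in the last section of \cite{DM}. If $u$ solves $(\mathcal N)_p$ with data $0$, then $\partial_tu=0$ by Theorem~\ref{dir}. So $u(t,x)=f(x)$ and $\M_2(\gm f)\in L^p$. For $p\le2$ this forces $\gm f=0$, since otherwise $\M_2(\gm f)(x)\gtrsim|x|^{-n/2}$ for large $|x|$. Finally, let $p>2$, $V\not\equiv0$ and $\dot\V_0^{1,p}=\dot\V^{1,p}$. Then $u$ solves $(\mathcal R)_p$ with data $f\in\dot\V_0^{1,p}$, and Theorem~\ref{reg} gives $\|\gm f\|_p\eqsim\|S(t\gt\partial_tu)\|_p=0$.
\end{proof}

\end{document}
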